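\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Hm}{H_{\mathrm{med}}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\QQ}{\mathsf{Q}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Large data scattering for the three-dimensional KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scattering is proved for large finite-energy solutions of the Kadomtsev--Petviashvili--I equation on $\R^3$. The product of mass and energy may be anything below $243/250$ of its value at the ground state solitary wave, which does not scatter. No symmetry is assumed, only a mild condition on low frequencies, and the convergence holds in all norms below the energy norm. The proof combines a trilinear restriction estimate with a rigidity argument: a localized wave below the threshold has to travel backwards, and such a wave loses mass by Cherenkov radiation.
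\end{abstract}

\maketitle

\section{Introduction}
This paper is about the long-time behavior of real-valued solutions to the Kadomtsev--Petviashvili--I equation
\begin{equation}\label{KP}\tag{KP-I}
\left.\begin{aligned}
\partial_tu+\partial_x^3u-\partial_x^{-1}\Delta_yu&=-\partial_x(u^2),\\
u(0)&=\phi,
\end{aligned}\right\}
\end{equation}
where $z=(x,y)\in\R\times\R^2$. Set
\[
M(f)=\int f^2,\quad A(f)=\int(\partial_xf)^2,\quad B(f)=\int|\partial_x^{-1}\nabla_yf|^2,\quad E(f)=\frac{A(f)+B(f)}2-\frac13\int f^3 .
\]
The mass $M$ and the energy $E$ are formally conserved. The equation is mass-supercritical and energy-subcritical. To a frequency $\zeta=(\xi,\eta)$ we attach its \emph{slope} $\sigma=\eta/\xi$ and its \emph{height} $\hh=(1+\xi^2+|\sigma|^2)^{1/2}$, and we let $\|f\|_{\cE^s}=\|\hh(D)^sf\|_{L^2}$. The energy space $\cE=\cE^1$ embeds into $L^{10/3}$, see \cite{dBS}. The linear flow is $S(t)=e^{it\omega(D)}$ with $\omega=\xi^3+|\eta|^2/\xi$. A \emph{weak solution} is a real-valued $u\in L^\infty(\R;\cE)\cap C(\R;L^2)$ with
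\[
\hat u(t,\zeta)=e^{it\omega}\hat\phi(\zeta)-i\xi\int_0^te^{i(t-\tau)\omega}\,\widehat{u^2}(\tau,\zeta)\,d\tau .
\]

The equation governs weakly transverse long waves, for instance in the transonic limit of the Gross--Pitaevskii equation \cite{CR}. Herr, Sanwal and Schippa \cite{HSS} proved local well-posedness for data with $\langle\xi\rangle^s\langle\sigma\rangle\hat\phi\in L^2$, $s>2$, and showed that Picard iteration fails in anisotropic Sobolev spaces. Their method goes back to the global theory in the energy space on $\R^2$ by Ionescu, Kenig and Tataru \cite{IKT}. Scattering is known for small localized solutions of KP-I on $\R^2$ \cite{HIT}. For the nonresonant KP-II equation, small data scattering was proved in \cite{HHK} on $\R^2$ and in \cite{KL} on $\R^3$. We know of no large data scattering result for \eqref{KP}.

Large solutions need not scatter. By de Bouard and Saut \cite{dBS}, the quotient $(M+A+B)^3/(\int f^3)^2$ attains its minimum on $\cE$. A suitable multiple $Q$ of a minimizer, called a \emph{ground state}, solves
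\[
Q-\partial_x^2Q+\partial_x^{-2}\Delta_yQ=Q^2,
\]
so that $Q(x-t,y)$ solves \eqref{KP}. These waves are unstable \cite{BL}. For the focusing Schr\"odinger equation the ground state determines the scattering threshold \cite{KM,DHR}, and it is natural to ask the same question here. Let
\[
\rr(f)=\frac{\|f\|_{L^2}\|\partial_xf\|_{L^2}}{\|Q\|_{L^2}\|\partial_xQ\|_{L^2}} .
\]
Our principal result reads as follows.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] Let $\phi\in\cE$ be real-valued with
\begin{equation}\label{eq:threshold}
M(\phi)E(\phi)<\tfrac{243}{250}\,M(Q)E(Q),\qquad \rr(\phi)<1 .
\end{equation}
Then \eqref{KP} has a global weak solution with
\begin{equation}\label{eq:trap}
\sup_{t\in\R}\rr(u(t))<\tfrac9{10}.
\end{equation}
\item[(ii)] Let $u$ be any weak solution satisfying \eqref{eq:trap}, and assume that $|D_x|^{-\delta_0}u(0)\in L^2$ for some $\delta_0>0$. Then there are $\phi_\pm\in\cE$ such that
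\[
\lim_{t\to\pm\infty}\|u(t)-S(t)\phi_\pm\|_{\cE^s}=0\qquad\text{for all }0\le s<1 .
\]
\end{enumerate}
\end{theorem}

The low-frequency condition involves no smallness. It holds if $\phi\in\cE\cap L^p$ for some $p<2$, and it holds for $Q$. Without it we still obtain decay in the mean.

\begin{theorem}\label{thm:decay}
Every weak solution satisfying \eqref{eq:trap} obeys $\lim_{T\to\infty}\frac1T\int_0^T\|u(t)\|_{L^3}\,dt=0$.
\end{theorem}

Three questions are left open. First, because of $Q$ the constant $243/250=0.972$ cannot be raised beyond $1$, but we do not close the remaining gap. Second, in $\cE$ itself we only get weak convergence. Third, we do not prove uniqueness of weak solutions. It is not needed, since both theorems apply to all weak solutions with \eqref{eq:trap}. For data satisfying \eqref{eq:threshold}, the bound \eqref{eq:trap} is automatic for any solution which is continuous in $\cE$ and does not gain energy, see Appendix \ref{app:exist}.

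\medskip

The proof has a nonperturbative and a perturbative part. If Theorem \ref{thm:decay} fails, then translates of $u$ converge in law to a random solution which is stationary in a moving frame. Two virial identities, the transverse one being that of \cite{Saut}, show that its mean velocity $c$ in the $x$-direction satisfies
\[
cM=-\Big\langle 3A+5B-\frac{10}3\int u^3\Big\rangle ,
\]
where the bracket denotes an average. The right-hand side is negative under \eqref{eq:trap}. A body moving backwards is supersonic for the long waves of \eqref{KP}. Since the source $u^2$ has positive integral, it then emits mass at a positive rate, which is impossible. This is a dynamical version of the mechanism by which Gravejat \cite{Gr} excluded supersonic travelling waves for the Gross--Pitaevskii equation. The ground state moves forwards, and this is why the argument stops short of it.

Decay in the mean yields times after which the linear evolution of $u$ is small in $L^\infty$ on each frequency block, as in \cite{Tao04,DM}. To deduce scattering we have to control resonant quadratic interactions globally in time, which Strichartz estimates cannot do. We use a trilinear restriction estimate with exponent below $1$. For fixed hypersurfaces such estimates are due to Bejenaru \cite{Be2}, and Bejenaru, Borges and Chan \cite{BBC} recently applied trilinear restriction theory to a quadratic Schr\"odinger equation on $\R^3$. We need a version which is almost sharp in two degenerate frequency ratios, and we prove it from scratch. Its small loss is compensated by frequency dependent time localization as in \cite{IKT,HSS}, with the length of an interval measured by a space-time norm of the solution.

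\subsection*{Outline}
Section \ref{sec:not} contains notation, function spaces and linear estimates. Trilinear estimates are the subject of Section \ref{sec:tri}, and they are turned into bilinear and short-time estimates in Section \ref{sec:bil}. In Section \ref{sec:vir} we justify the virial identities for weak solutions. Theorem \ref{thm:decay} is proved in Section \ref{sec:decay} and Theorem \ref{thm:main}(ii) in Section \ref{sec:proof}. The restriction estimate is proved in Appendix \ref{app:restr}, and Theorem \ref{thm:main}(i) in Appendix \ref{app:exist}.

\section{Notations and function spaces}\label{sec:not}
\subsection{Frequency decompositions}
We use $K,N\in2^{\Z}$ for $x$-frequencies and $H\in 2^{\mathbb N_0}$ for heights. Let $P_N$ and $\Pi_H$ be smooth dyadic projections to $|\xi|\sim N$ and $\hh\sim H$. The operator $P_N\Pi_H$ vanishes unless $N\lesssim H$, and its kernel is bounded in $L^1$. Its symbol is supported in a set of measure $O(N^3H^2)$ on which $|\eta|\lesssim NH$. Three heights are ordered as $H_{\min}\le\Hm\le H_{\max}$.

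Implicit constants may depend on a bound $E_0$ for $\sup_t\|u(t)\|_{\cE}$ and on the small exponents below. Since $u^2\in L^1\cap L^{5/3}$, the Hausdorff--Young inequality gives
\begin{equation}\label{eq:trivial}
\|P_N\Pi_H\partial_x(u^2)\|_{L^2}\lesssim\min\{N^{5/2}H,\ N(N^3H^2)^{1/10}\},\qquad \|\Pi_H\partial_x(u^2)\|_{L^2}\lesssim H^{3/2}.
\end{equation}
Hence weak solutions bounded by $E_0$ are equicontinuous in $L^2$. As $|\zeta|\lesssim\hh^2$, they form a compact subset of $C_{\rm loc}(\R;L^2_{\rm loc})$. To pass to the limit in the equation, test with functions whose Fourier transform lies in $C_c^\infty(\{\xi\ne0\})$.

The Galilean transformation
\begin{equation}\label{eq:gal}
u\mapsto u(t,x+\sigma_0\cdot y+|\sigma_0|^2t,y+2\sigma_0t)
\end{equation}
shifts all slopes by $\sigma_0$. It preserves \eqref{KP}, the linear flow, $M$ and $A$.

\subsection{Function spaces}
For a right-continuous scalar function $f$ on an interval $J$, let $\|f\|_{V^2}^2=\sup|f|^2+\sup\sum_j|f(t_j)-f(t_{j-1})|^2$, the last supremum being over increasing sequences in $J$. As in \cite{HTT}, put
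\[
\|u\|_{Y(J)}^2=\int\|e^{-it\omega(\zeta)}\hat u(t,\zeta)\|_{V^2}^2\,d\zeta .
\]
This norm dominates the $V^2(J;L^2)$-norm of $S(-t)u(t)$. We use the following standard facts, see \cite[Section 2]{HHK} and \cite{HTT}.
\begin{enumerate}
\item[(Y1)] Bounded Fourier multipliers and functions of $t$ of bounded variation act boundedly on $Y$. The norm is square summable over frequency sets of bounded overlap. For consecutive closed intervals, $\|u\|^2_{Y(\bigcup J_j)}\lesssim\sum\|u\|^2_{Y(J_j)}$.
\item[(Y2)] If $F\in L^1(J;L^2)$, then $\|\int_{\inf J}^tS(t-\tau)F\,d\tau\|_{Y(J)}\lesssim\sup_{\|v\|_{Y(J)}\le1}|\int_{J\times\R^3}Fv|\lesssim\|F\|_{L^1L^2}$.
\item[(Y3)] Every $u\in Y$ is a sum $\sum_{k\ge0}u^k$ with $u^k=\sum_l1_{J_{k,l}}(t)S(t)f_{k,l}$. For each $k$ there are $O(4^k)$ disjoint intervals $J_{k,l}$, and $\|f_{k,l}\|_{L^2}\lesssim2^{-k}\|u\|_Y$. The Fourier support is not enlarged.
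\item[(Y4)] The smooth projections $\cM_{<L}$ and $\cM_{\ge L}$ to $|\tau-\omega|\lesssim L$ and $|\tau-\omega|\gtrsim L$ are bounded on $Y(\R)$, and $\|\cM_{\ge L}u\|_{L^2_{t,z}}\lesssim L^{-1/2}\|u\|_Y$.
\end{enumerate}

We write $X^q(J)=L^q_t(J;L^\infty_yL^q_x)$. The $Y$- and $X^q$-norms are invariant under \eqref{eq:gal} and under rotations in $y$. Fix $0<\beta\le1/30$ and from Section \ref{sec:tri} on let $1/q=1/2-\beta$. Define
\begin{align*}
\|u\|_{Z(J)}^q&=\sum_{K,H}\big(H^{-3}K^{-\frac12-4\beta}\|P_K\Pi_Hu\|_{X^q(J)}\big)^q,\\
\|u\|_{W(J)}&=\sup_HH^{-3/2}\sum_K(1+K^{-1/4})\|P_K\Pi_Hu\|_{Y(J)} .
\end{align*}

\subsection{Linear Strichartz estimates}
Integration in $\eta$ shows that the kernel of $S(t)P_N$ is a constant multiple of
\[
t^{-1}\int\chi(\xi/N)\,\xi\, e^{i\xi(x-|y|^2/4t)+it\xi^3}d\xi
\]
with a bump function $\chi$. By van der Corput's lemma,
\begin{equation}\label{eq:disp}
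\|S(t)P_N\Pi_H\|_{L^1\to L^\infty}\lesssim\min\{N^3H^2,\ N^2|t|^{-1},\ N^{1/2}|t|^{-3/2}\},
\end{equation}
and the last two bounds hold without $\Pi_H$.

\begin{lemma}\label{lem:str}
Let $u$ have Fourier support in $|\xi|\sim N$.
\begin{enumerate}
\item[(a)] If $p>2$ and $\frac2p+\frac3r=\frac32$, then $\|u\|_{L^p_tL^r_z}\lesssim N^{\frac1{3p}}\|u\|_Y$.
\item[(b)] If, for some $\sigma_0$, the vector $\eta-\xi\sigma_0$ stays in a square of side $\ell$, then $\|u\|_{L^8_tL^4_z}\lesssim N^{-1/8}\ell^{1/2}\|u\|_Y$.
\item[(c)] If $\hh\lesssim H$ and $2<q<\infty$, then $\|u\|_{X^q}\lesssim N^{\frac32-\frac2q}H^{1-\frac2q}\|u\|_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (Y3) it suffices to treat free solutions. Part (a) follows from \eqref{eq:disp} and $TT^*$. In (b) we may take $\sigma_0=0$. For fixed $\eta$ we have $|\partial_\xi^2\omega|\ge6|\xi|$, so the one-dimensional Strichartz estimate bounds the $L^8_tL^4_xL^2_y$-norm with constant $N^{-1/8}$. Now use Bernstein's inequality in $y$. For (c), fix $\xi$ and let $\frac1q+\frac1r=\frac12$. The Strichartz estimate for the Schr\"odinger equation on $\R^2$ bounds the $L^q_tL^r_yL^2_x$-norm with constant $N^{1/q}$. Bernstein's inequality costs $N^{1/2-1/q}$ in $x$ and $(NH)^{2/r}$ in $y$.
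\end{proof}

In particular, (c) gives $\|u\|_{Z(J)}\lesssim\|u\|_{W(J)}$.

\section{Resonance and trilinear estimates}\label{sec:tri}
If $\zeta_1+\zeta_2+\zeta_3=0$, the three slopes are collinear, and
\begin{equation}\label{eq:res}
\nu:=\frac{\sigma_1-\sigma_2}{\xi_3}=\frac{\sigma_2-\sigma_3}{\xi_1}=\frac{\sigma_3-\sigma_1}{\xi_2},\qquad \sum_j\omega(\zeta_j)=\xi_1\xi_2\xi_3(3-|\nu|^2).
\end{equation}
Throughout, $|\xi_1|\sim K\lesssim N\sim|\xi_2|\sim|\xi_3|$ and $\Gamma=2+N/K$.

Consider a triple with $|\nu|\sim1$. After a rotation and a Galilean transformation, $\sigma_2=0$ and $\sigma_1,\sigma_3$ lie on the first axis. Write $\sigma=(\sigma^{(1)},\sigma^{(2)})$. For $K\lesssim s\le N$ and small $\kappa$ let
\begin{align*}
\Sigma_1&=\{|\xi-\xi_1|\le\kappa K,\ |\sigma-\sigma_1|\le\kappa s\},\\
\Sigma_j&=\{|\xi-\xi_j|\le\kappa K,\ |\sigma^{(1)}-\sigma_j^{(1)}|\le\kappa K,\ |\sigma^{(2)}|\le\kappa Ks/N\},\qquad j=2,3 .
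\end{align*}
With $T_0=N/(Ks)^2$, introduce the coordinates
\begin{equation}\label{eq:coord}
t'=\frac t{T_0},\qquad x'=\frac{x+3\xi_2^2t}{NKT_0},\qquad y_1'=\frac{y_1}{KT_0},\qquad y_2'=Ks\,y_2 .
\end{equation}
A \emph{cell} $\cc$ is a unit lattice cube in these coordinates. The following estimate is proved in Appendix \ref{app:restr}.

\begin{proposition}[Trilinear restriction estimate]\label{prop:restr}
There is $p_*<1$ with the following property. For every $\varepsilon>0$ there is $\kappa>0$ such that all $u_j\in Y(\R)$ with Fourier support in $\Sigma_j$ satisfy
\[
\Big(\sum_{\cc}\|u_1u_2u_3\|_{L^1(\cc)}^{p_*}\Big)^{1/p_*}\lesssim\Gamma^\varepsilon\,\frac{s^{1/2}}N\prod_j\|u_j\|_Y .
\]
\end{proposition}

\begin{proposition}\label{prop:tri}
Let $u_1,u_2,u_3\in Y(J)$ have $x$-frequencies $N_1=K\lesssim N_2\sim N_3\sim N$ and heights $\sim H_j$. Let $\Lambda=\int_{J\times\R^3}u_1u_2u_3$, and set
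\[
G=N^{-1/2}\ \text{ if }H_{\max}\sim H_{\min},\qquad G=\Big(\frac{H_{\min}}{\Hm H_{\max}}\Big)^{1/2}\ \text{ otherwise}.
\]
The following statements hold uniformly in $J$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$, $|\Lambda|\lesssim\Gamma^\varepsilon G\prod\|u_j\|_Y$.
\item[(ii)] There is $\gamma=\gamma(\beta)>0$ such that, if $K\ll N$ and $\|(\partial_t-i\omega(D))u_1\|_{L^\infty L^2}\lesssim K^{5/2}H_1$, then
\[
N|\Lambda|\lesssim(K/N)^\gamma H_1^2\,(1+\|u_1\|_Y+\mathfrak r)\,\|u_2\|_Y\|u_3\|_Y,
\]
where $\mathfrak r=\min\{\langle N\rangle^{1+4\beta}K^{-\frac12-4\beta}\|u_1\|_{X^q(J)},\ \langle N\rangle^{\frac12+\beta}|J|^{\frac12}\|u_1\|_Y\}$.
\item[(iii)] If the $N_j,H_j$ are fixed, the $Y$-norms stay bounded, and one of the norms $\|u_j\|_{L^4(J\times\R^3)}$ tends to $0$, then $\Lambda\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Extend the functions by zero outside $J$, and let $s=\min(H_1,N)$.

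\emph{Decomposition.} Split $u_1$ smoothly into pieces indexed by $\Theta$. On each piece, $\xi$ lies in an interval of length $\ll\kappa K$ and $\sigma$ lies in a square of side $\ll\kappa s$ with center $\sigma_\Theta$. These multipliers have kernels bounded in $L^1$. Fix a small constant $c$ and a large dyadic constant $C$. Call the pair $(\Theta,\sigma_2)$
\begin{itemize}
\item \emph{close} if $|\sigma_2-\sigma_\Theta|_\infty\le cN$;
\item \emph{far} if $\sigma_2$ and $\sigma_\Theta$ do not lie in equal or adjacent dyadic squares of side $CN$;
\item \emph{intermediate} otherwise.
\end{itemize}
In these three cases $|\nu|\le1$, $|\nu|\ge2$ and $|\nu|\sim1$, respectively. Partition the far pairs, in Whitney's manner, into products of dyadic squares of side $D\ge CN$ at distance $\sim D$. For close and intermediate pairs put $D=N$ and treat each $\Theta$ separately.

In each resulting piece all three slopes lie in one square of side $O(D)$, by \eqref{eq:res}. For fixed $D$ these squares have bounded overlap. By (Y1) and Cauchy--Schwarz it therefore suffices to estimate one piece for each $D$. We claim that a piece is bounded by
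\begin{equation}\label{eq:piece}
\Gamma^\varepsilon\,\frac{(\ell/K)^{1/2}}D\prod\|u_j\|_Y,\qquad \ell=\min\{KD,N_1H_1,N_2H_2,N_3H_3\}.
\end{equation}

\emph{Close and far pieces.} By \eqref{eq:res}, one factor has modulation at least $L\sim KD^2$. For some $\sigma_0$, one of the factors has $\eta-\xi\sigma_0$ in a square of side $O(\ell)$. By orthogonality we may assume the same for the other two. We use (Y4) for the factor of high modulation and Lemma \ref{lem:str}(a),(b) for the remaining two. If the former is $u_3$, we get
\begin{equation}\label{eq:nonres}
\|\cM_{\ge L}u_3\|_{L^2}\|u_1\|_{L^{8/3}L^4}\|u_2\|_{L^8L^4}\lesssim\Big(\frac KN\Big)^{1/8}\frac{(\ell/K)^{1/2}}D\prod\|u_j\|_Y .
\end{equation}
The case of $u_2$ is symmetric. If it is $u_1$, we place $u_2$ in $L^{8/3}L^4$ and $u_3$ in $L^8L^4$, and get the same bound without the factor $(K/N)^{1/8}$.

\emph{Intermediate pieces.} Here $\ell\sim Ks$. Decompose $u_2$ and $u_3$ into boxes in the variables $(\xi,\eta-\xi\sigma_\Theta)$, with sides $\ll\kappa K$ in the first variable and $\ll\kappa Ks$ in the other two. Each box of $u_2$ interacts with $O(1)$ boxes of $u_3$, and conversely. Pick an interacting triple of frequencies and normalize it as above. On a box of $u_2$ or $u_3$, the slope moves by $\ll\kappa K$ along $\sigma-\sigma_\Theta$ and by $\ll\kappa Ks/N$ in other directions. The vector $\sigma-\sigma_\Theta$ makes an angle $\ll s/N$ with the first axis. Thus the three supports lie in $\Sigma_1,\Sigma_2,\Sigma_3$, and Proposition \ref{prop:restr} gives \eqref{eq:piece}.

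\emph{Proof of} (i). If $H_{\max}\sim H_{\min}$, use $\ell\le KD$ and sum over $D\ge N$. Otherwise $D\sim H_{\max}$. Indeed, the frequency of largest height either has $|\xi|\sim H_{\max}$, or its slope is at distance $\sim H_{\max}$ from that of the frequency of smallest height. It remains to check that $\ell/K\lesssim H_{\min}H_{\max}/\Hm$. This is clear if $H_1=H_{\min}$ or $\Hm\sim H_{\min}$. In the remaining case, say $H_3\ll H_1,H_2$. Since $N\lesssim H_3$, we have $|\sigma_j|\sim H_j$ for $j=1,2$, and $\eta_1+\eta_2+\eta_3=0$ forces $KH_1\sim NH_2$. Hence $H_2\lesssim H_1$ and $\ell/K\lesssim NH_3/K\sim H_3H_1/H_2$, as required.

\emph{Proof of} (ii). For the close and far pieces, extend $u_1$ outside $J$ as a free solution instead. The bound \eqref{eq:nonres} is acceptable because $\ell\le KH_1$. If $u_1$ has high modulation, we interpolate (Y4) with $\|\cM_{\ge L}u_1\|_{L^\infty L^2}\lesssim L^{-1}K^{5/2}H_1$. This gives
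\[
N\|\cM_{\ge L}u_1\|_{L^4L^2}\|u_2\|_{L^{8/3}L^4}\|u_3\|_{L^{8/3}L^4}\lesssim K^{1/2}N^{5/4}D^{-3/2}H_1^{1/2}\|u_1\|_Y^{1/2}\|u_2\|_Y\|u_3\|_Y .
\]
The sum over $D\ge N$ is acceptable, since $K^{1/2}N^{-1/4}\lesssim(K/N)^{1/4}H_1^{1/4}$.

Now consider two interacting boxes in an intermediate piece. Keep $\zeta_2+\zeta_3$ and $\eta_2-\xi_2\sigma_\Theta$ fixed. By \eqref{eq:res}, the $\xi_2$-derivative of $\omega(\zeta_2)+\omega(\zeta_3)$ is
\[
(3+|\nu|^2)(\xi_2^2-\xi_3^2)+O(\kappa NK),
\]
which has size $NK$. By Plancherel and Cauchy--Schwarz, the product of two free solutions is therefore bounded in $L^2_{t,z}$ with constant $Ks(NK)^{-1/2}$. Decompose $u_2,u_3$ by (Y3). On a cell, Bernstein's inequality improves this bound for $u_2^ku_3^{k'}$ by the factor $\min\{1,\Gamma^C2^{-\max(k,k')}\}$. Summing in $k,k'$, we obtain
\[
\|u_1u_2u_3\|_{L^1(\cc)}\lesssim\Gamma^\varepsilon\frac{s^{1/2}}N\,R\,\|u_2\|_Y\|u_3\|_Y,\qquad R=(NKs)^{1/2}\sup_{\cc}\|u_1\|_{L^2(\cc)} .
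\]
A cell has duration $T_0$. At each time it lies over a $y$-rectangle of area $T_0/s$, and its $x$-sections have length $NKT_0$. So H\"older's inequality gives
\[
R\lesssim(NKT_0)^{1/2}(NKT_0^2)^\beta\|u_1\|_{X^q}=(K/N)^\beta(N/s)^{1+4\beta}K^{-\frac12-4\beta}\|u_1\|_{X^q}.
\]
Also $R\lesssim(NKs|J|)^{1/2}\|u_1\|_Y$. Thus $R\lesssim(K/N)^\beta H_1\mathfrak r$. We interpolate this $\ell^\infty$-bound over cells with the $\ell^{p_*}$-bound of Proposition \ref{prop:restr}. This proves (ii) with $\gamma=\beta(1-p_*)/2$.

\emph{Proof of} (iii). Now there are finitely many pieces. All cutoffs are smooth or polyhedral in $\zeta$, hence bounded on $L^4$. For fixed frequencies the modulation projections are bounded on $L^4_{t,z}$ too. On intermediate pieces $\sup_\cc\|u_1u_2u_3\|_{L^1(\cc)}\to0$, and we interpolate as before. On the other pieces, the factor of high modulation is bounded in $L^2\cap L^\infty$ and the other two are bounded in $L^{10/3}\cap L^\infty$. We apply H\"older's inequality with exponents $(2,4,4)$ if the small factor is one of the latter. Otherwise we use $(\frac52,\frac{10}3,\frac{10}3)$.
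\end{proof}

\section{Bilinear and short-time estimates}\label{sec:bil}
\subsection{Dyadic estimates}
Let
\[
\cI(v_1,v_2)(t)=-\int_{\inf J}^tS(t-\tau)\partial_x(v_1v_2)\,d\tau .
\]
We call $v$ \emph{tame} on $J$ if $\|(\partial_t-i\omega(D))P_K\Pi_Hv\|_{L^\infty L^2}\lesssim K^{5/2}H$ for all $K,H$, and if $|J|\le1$ or $\|v\|_{Z(J)}\lesssim1$. Free solutions and weak solutions satisfy the first condition, by \eqref{eq:trivial}. Put $\varepsilon_0=1/100$ and $a^*=a+a^{1-\varepsilon_0}$.

\begin{proposition}\label{prop:bil}
Let $v_1,v_2$ be tame and $\|\Pi_{H_j}v_j\|_{Y(J)}\le a_j$. For some $\varepsilon_1>0$,
\begin{equation}\label{eq:block}
\big\|P_{N_0}\Pi_{H_0}\cI(P_{N_1}\Pi_{H_1}v_1,P_{N_2}\Pi_{H_2}v_2)\big\|_{Y(J)}\lesssim\Big(\frac{N_{\min}}{N_{\max}}\Big)^{\varepsilon_1}H_{\max}^{\varepsilon_0}\,G_0\,N_0^*\,a_1^*a_2^* .
\end{equation}
Here $G_0=N_0^{-1/2}$ if $H_{\max}\sim H_{\min}$, and $G_0=H_{\min}(H_0H_1H_2)^{-1/2}$ otherwise.
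\end{proposition}
\begin{proof}
By (Y2), the left-hand side is bounded by $N_0|\Lambda|$, where the third function has unit $Y$-norm. Note that $H_{\max}^{-1}\lesssim G\lesssim G_0$. If $N_0\sim N_{\min}$, we apply Proposition \ref{prop:tri}(i) and use $N_{\max}\lesssim H_{\max}$.

Otherwise, say $K=N_1\ll N_0\sim N_2=N$. Take the geometric mean of (i) and (ii) with weights $1-\vartheta$ and $\vartheta$, choosing $\varepsilon=\gamma\vartheta/2$ in (i). The left-hand side of \eqref{eq:block} is then
\begin{equation}\label{eq:mean}
\lesssim(NG)^{1-\vartheta}(K/N)^{\gamma\vartheta/2}H_1^{2\vartheta}(1+a_1+\mathfrak r)^\vartheta a_1^{1-\vartheta}a_2 .
\end{equation}
Tameness gives $\mathfrak r\lesssim H_{\max}^5(1+a_1)$, so it suffices to take $\vartheta$ small.
\end{proof}

The first factor in \eqref{eq:block} takes care of the sums over $N_1$ and $N_2$.

\begin{corollary}\label{cor:weak}
If $v_1,v_2$ are tame and $\|\Pi_Hv_j\|_{Y(J)}\le a_{j,H}$, then
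\[
\|\cI(v_1,v_2)\|_{W(J)}\lesssim\prod_{j=1,2}\sum_HH^{-\frac12+2\varepsilon_0}a_{j,H}^* .
\]
The right-hand side even bounds the sum over all blocks of the majorants \eqref{eq:block}, taken with the weights of the $W$-norm.
\end{corollary}
\begin{proof}
We have
\[
H_0^{-3/2}\sum_{N_0\lesssim H_0}(1+N_0^{-1/4})N_0^*G_0\lesssim\frac{H_{\min}}{H_0}(H_1H_2)^{-1/2},\qquad \frac{H_{\min}}{H_0}H_{\max}^{\varepsilon_0}\lesssim H_0^{-\varepsilon_0}(H_1H_2)^{2\varepsilon_0}.\qedhere
\]
\end{proof}

\subsection{Short-time estimates for weak solutions}
\begin{proposition}\label{prop:short}
Let $u$ be a weak solution bounded by $E_0$.
\begin{enumerate}
\item[(a)] If $|J|\le H^{-4/3}$, then $\|\Pi_Hu\|_{Y(J)}\lesssim H^{-1}$.
\item[(b)] There is $H_*=H_*(E_0,\beta)$ with the following property. Let $J_0=[t_0,t_1]$ and $\|u\|_{Z(J_0)}\le1$. Suppose that $\|\Pi_H(u-S(t-t_0)u(t_0))\|_{Y(J_0)}\le H^{-1}$ for $H\le H_*$. Then for all $H$,
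\[
\|\Pi_Hu\|_{Y(J_0)}\lesssim H^{-1}+H^{1/4}\|u\|_{Z(J_0)}^{q/2}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For subintervals $J$ of $J_0$ define a clock $\mathfrak t_H(J)$ as follows. In case (a), $J_0$ is any unit interval and $\mathfrak t_H(J)=H_*^2H^{4/3}|J|$. In case (b), $\mathfrak t_H(J)=H^{5/2}\|u\|_{Z(J)}^q$. Both clocks are additive and continuous in $J$. For $\lambda>0$ let
\[
F(\lambda)=1+\sup\big\{H\|\Pi_Hu\|_{Y(J)}:\ \mathfrak t_H(J)+\lambda H^{5/2}|J|\le1\big\}.
\]
By \eqref{eq:trivial}, $\|\Pi_Hu\|_{Y(J)}\lesssim H^{-1}+|J|H^{3/2}$, so $F(1)\lesssim1$. Bisection gives $F(\lambda/2)\lesssim F(\lambda)$. We will show that, for some $\gamma'>0$ and with constants independent of $H_*$ and $\lambda$,
\begin{equation}\label{eq:F}
F(\lambda)\lesssim1+H_*^{-\gamma'}F(\lambda)^2 .
\end{equation}
For large $H_*$, induction then gives $F(2^{-k})\lesssim1$ uniformly in $k$. Both claims follow by subdividing the interval and using (Y1).

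Let $(H,J)$ be admissible in the definition of $F=F(\lambda)$. If $H\le H_*$, then $H\|\Pi_Hu\|_{Y(J)}\lesssim1$. In case (a) this holds because $|J|\le H^{-5/2}$, and in case (b) it holds by hypothesis. So let $H>H_*$. Subdivision of $J$ gives
\[
\|\Pi_{H'}u\|_{Y(J)}\lesssim F\,H'^{-1}\max\{1,(H'/H)^{5/4}\}\qquad\text{for all }H' .
\]
We estimate the blocks of $\Pi_H\cI(u,u)$ with input heights $H_1\le H_2$.

\emph{Blocks with $N_0\lesssim H_1$.} If $H\lesssim H_2$, we sum \eqref{eq:block} over $N_0\lesssim H_{\min}$. If $H\gg H_2$, then $N_2\lesssim H_1$ and $N_0H\sim|\eta_0|\lesssim H_1H_2$, so we only sum over $N_0\lesssim H_1H_2/H$. Multiplied by $H$, the results are at most $F^2H_{\max}^{4\varepsilon_0}$ times
\[
\begin{cases}
H^{-1/2},&H_1\le H_2\ll H,\\
H_1^{1/2}H^{-3/4}H_2^{-1/4},&H_1\le H\lesssim H_2,\\
(H_1H_2)^{-1/4},&H\le H_1\le H_2 .
\end{cases}
\]
Each of these is $O((HH_{\max})^{-1/4})$. The sum over $H_1,H_2$ is therefore $O(F^2H^{-1/4})$.

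\emph{Blocks with $N_0\gg H_1$.} Then $K=N_1\ll N_0\sim N_2=N$, and $H_2\sim H$ by \eqref{eq:res}. So $G\sim H_1^{1/2}/H$. In case (a) we have $\langle N\rangle^{1/2+\beta}|J|^{1/2}\lesssim1$. In case (b) we have $\langle N\rangle^{1+4\beta}\|u\|_{Z(J)}\lesssim1$, because $1+4\beta\le\frac5{2q}$. In both cases $\mathfrak r\lesssim H_1^3F$. With $\vartheta=1/30$, \eqref{eq:mean} bounds $H$ times the block by
\[
F^2H_1^{-1/4}(N/H)^{1/2}(K/N)^{\gamma\vartheta/2}.
\]
Summing over $K\lesssim H_1$, $N\lesssim H$ and $H_1$ gives $O(F^2H^{-\gamma\vartheta/2})$. This proves \eqref{eq:F}.
\end{proof}

\section{Virial identities}\label{sec:vir}
Let $u$ be a weak solution and $v=\partial_x^{-1}\nabla_yu$. The energy bound alone does not justify the usual integrations by parts. We combine Proposition \ref{prop:short}(a) with the commutator identity of Constantin, E and Titi \cite{CET}. If $U=\chi*u$ with $\int\chi=1$, and $\delta_{z'}u=u(\cdot-z')-u$, it reads
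\begin{equation}\label{eq:cet}
\mathcal R:=\chi*(u^2)-U^2=\int\chi(z')(\delta_{z'}u)^2dz'-(u-U)^2 .
\end{equation}

\begin{lemma}\label{lem:mass}
Let $\psi(t,z)$ be bounded, with bounded derivatives of first order in $t$ and of all orders in $z$. Then
\[
\frac d{dt}\int\psi u^2=\int(\psi_t+\psi_{xxx})u^2+\psi_x\Big(-3u_x^2+|v|^2+\frac43u^3\Big)-2\nabla_y\psi\cdot v\,u .
\]
In particular, $M$ is conserved.
\end{lemma}
\begin{proof}
We work on a unit time interval. Split it into intervals of length $H^{-4/3}$ and use Lemma \ref{lem:str}(a) with $(p,r)=(4,3)$. Proposition \ref{prop:short}(a) then gives, for any multiplier $m$,
\[
\|m(D)\Pi_Hu\|_{L^3_{t,z}}\lesssim H^{-7/12}\sup_{\hh\sim H}|m| .
\]
Mollify at the scales $R^{-1}$ in $x$ and $R^{-2}$ in $y$. Integration by parts gives the identity for $U$ with the additional term $2\int\partial_x(\psi U)\mathcal R$. By the last display, $\|\partial_x(\psi U)\|_{L^3}\lesssim R^{5/12}$ and $\|\mathcal R\|_{L^{3/2}}\lesssim R^{-7/6}$. Let $R\to\infty$.
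\end{proof}

For $K_0>0$ write $u=u^\flat+u^\sharp$, where $u^\flat$ is the sharp restriction to $|\xi|\le K_0$. We have $\|\nabla_yu^\flat\|_{L^2}\lesssim K_0$. Also $\|(u^2)^\flat\|_{L^2}\lesssim K_0^{1/2}\|u\|^2_{L^4_yL^2_x}\lesssim K_0^{1/2}$, since $\cE\subset L^2_xH^{1/2}_y$.

\begin{lemma}\label{lem:mom}
Let $\Psi(t,y)=\Psi_0(y-y(t))$, where $y(t)$ is Lipschitz and $\Psi_0:\R^2\to\R^2$ is the Fourier transform of a finite measure supported in the unit ball. Then
\begin{align*}
\frac d{dt}\int\Psi\cdot v^\sharp u^\sharp={}&\int\Psi_t\cdot v^\sharp u^\sharp-2\sum_{i,j}\partial_i\Psi_j\,v_i^\sharp v_j^\sharp+\frac12(\Delta_y\dv\Psi)(\partial_x^{-1}u^\sharp)^2\\
&+\int\dv\Psi\Big(\frac13u^3-u^\flat u^2\Big)+O\big(\|\Psi\|_{L^\infty}K_0^{3/2}\big).
\end{align*}
In particular, $P=\int uv$ is conserved.
\end{lemma}
\begin{proof}
Mollify in $y$ only, at scale $R^{-1}$. The Airy term does not contribute, since $\Psi$ is independent of $x$. The linear part of the equation produces the first line, with $U$ in place of $u$. The nonlinear part produces
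\[
\int\chi*(u^2)\,\big(\dv\Psi\,U^\sharp+2\Psi\cdot\nabla_yU^\sharp\big).
\]
Write $U^\sharp=U-U^\flat$. The term containing $\nabla_yU^\flat$ is $O(\|\Psi\|_{L^\infty} K_0^{3/2})$, and $2\int U^2\Psi\cdot\nabla_yU=-\frac23\int\dv\Psi\,U^3$. It remains to show that $\iint\mathcal R\,\Psi\cdot\nabla_yU\to0$ on a unit time interval as $R\to\infty$.

By \eqref{eq:cet}, this is an average of trilinear integrals in $u$ with the weight $\Psi$. One factor carries a multiplier $O(|\eta|1_{|\eta|\lesssim R})$, and the other two carry multipliers $O(\min\{1,|\eta|/R\})$. Decompose the factors dyadically, with $x$-frequencies $K\lesssim N\sim N$. On a block, the product of the three bounds is $O(\min_jN_jH_j)$, and it tends to $0$ as $R\to\infty$. So we only need a summable majorant.

If $N\le1$, put the factor of smallest height in $L^\infty$, where it is $O(1)$, and the other two in $L^2$. The block is bounded by $(KH_{\max})^{1/4}H_{\min}^{3/4}(\Hm H_{\max})^{-1}$, which is summable.

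If $N>1$, write $\Psi$ as a superposition of exponentials $e^{i\eta_0\cdot(y-y(t))}$ with $|\eta_0|\le1$. Attach the exponential to a factor of $x$-frequency $N$. This changes its slope by $O(1)$ and $\omega$ by $O(H_{\max})$. On intervals of length $H_{\max}^{-4/3}$ its $Y$-norm therefore changes by a bounded factor. By Propositions \ref{prop:tri}(i) and \ref{prop:short}(a), the block is
\[
\lesssim H_{\max}^{4/3}\,\Gamma^\varepsilon\,\frac{G\min_jN_jH_j}{H_1H_2H_3}.
\]
The fraction is $O(H_{\max}^{-3/2})$. To see this, use $\min_jN_jH_j\lesssim KH_{\max}$ if the heights are comparable, and $\min_jN_jH_j\lesssim H_{\min}^2$ otherwise. The fraction is also $O(H_{\max}K/N)$. A geometric mean gives the summable bound $(K/N)^\varepsilon H_{\max}^{-1/6+5\varepsilon}$.

For the conservation of $P$, take $\Psi$ constant and let $K_0\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:decay}}\label{sec:decay}
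We use the sharp Gagliardo--Nirenberg inequality from Appendix \ref{app:exist},
\begin{equation}\label{eq:GN}
\Big(\int f^3\Big)^2\le6\,\rr(f)A(f)B(f).
\end{equation}
Since $3A+5B\ge\sqrt{60AB}$, it implies
\begin{equation}\label{eq:coercive}
3A(f)+5B(f)-\frac{10}3\int f^3>0\qquad\text{if }0<\rr(f)<\frac9{10}.
\end{equation}
Suppose that $u$ violates Theorem \ref{thm:decay}.

\subsection{A stationary solution}
Let $\mathcal S$ be the set of weak solutions whose $\cE$-norm and whose value of $\rr$ are bounded by the corresponding suprema for $u$. It is compact in $C_{\rm loc}(\R;L^2_{\rm loc})$. A point of $\Omega=\mathcal S\times(\R^3)^\Z$ is a solution $\tilde u$ together with a sequence $(d_n)$. The latter defines a path by $z_0=0$ and $z_{n+1}=z_n+d_n$. The shift
\[
(\tilde u,(d_n))\mapsto\big(\tilde u(1+\cdot,d_0+\cdot),(d_{n+1})\big)
\]
is a homeomorphism of $\Omega$.

\begin{lemma}
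There is an ergodic shift-invariant probability measure on $\Omega$ with $\EE|d_0|<\infty$ and $\tilde u\neq0$ almost surely.
\end{lemma}
\begin{proof}
By Fatou's lemma, after a time translation, $\|u(k)\|_{L^3}$ is bounded below on a set of $k\in\mathbb N$ of positive upper density. High frequencies of $u(k)$ are uniformly small in $L^2$, hence in $L^3$. So for these $k$ a fixed smooth low-frequency projection of $u(k)$ is bounded below in $L^\infty$. Consequently some unit ball carries mass at least $m_0>0$.

Let $\rho_k=u(k)^2dz/M(u)$. Apply Lemma \ref{lem:mass} to the mollification at unit scale of a bounded $1$-Lipschitz function $\psi$. This gives $|\int\psi\,d(\rho_{k+1}-\rho_k)|\lesssim1$. By Kantorovich duality \cite[Theorem 5.10]{Vi}, $\rho_k$ and $\rho_{k+1}$ can be coupled with mean distance $O(1)$. Gluing the couplings, we get random points $\bar z_k$ with laws $\rho_k$ and $\EE|\bar z_{k+1}-\bar z_k|\lesssim1$.

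Choose $k$ uniformly in $\{1,\dots,n\}$ and consider the law of
\[
\big(u(k+\cdot,\bar z_k+\cdot),(\bar z_{k+j+1}-\bar z_{k+j})_j\big).
\]
These laws are tight. Every limit as $n\to\infty$ is shift-invariant and has $\EE|d_0|<\infty$. The closed set $\{\int_{|z|\le2}\tilde u(0)^2\ge m_0\}$ has positive measure for a suitable limit. Finally, pass to an ergodic component.
\end{proof}

We write $u$ for $\tilde u$ from now on. The conserved quantities $M>0$ and $P$ are almost surely constant. By Birkhoff's theorem, $z_n/n\to\EE d_0=(c,c_y)$ almost surely as $n\to\pm\infty$. Apply \eqref{eq:gal} with $\sigma_0=c_y/2$ to the solution and to the path. This preserves stationarity and \eqref{eq:trap}, so we may assume $c_y=0$. Let $(x(t),y(t))$ be the piecewise linear interpolation of $z_n=(x_n,y_n)$.

\subsection{The solution travels backwards}
Use Lemma \ref{lem:mass} with $\psi=L\arctan((x-x(t))/L)$, integrate over $[0,1]$ and take expectations. The boundary terms cancel by stationarity. As $L\to\infty$, dominated convergence gives
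\begin{equation}\label{eq:vx}
cM=\EE\int_0^1\Big(-3A+B+\frac43\int u^3\Big)dt .
\end{equation}

Next use Lemma \ref{lem:mom} with $K_0=1/L$ and $\Psi_0=L\Theta(\cdot/L)$. Here $\Theta$ is a Schwartz vector field with spectrum in the unit ball and $D\Theta(0)=\mathrm{Id}$. Let $L\to\infty$. The term with $\Psi_t$ tends in expectation to $-c_y\cdot P=0$. The term with $\Delta_y\dv\Psi$ is $O(\|K_0\partial_x^{-1}u^\sharp\|_{L^2}^2)$, which tends to $0$ by dominated convergence. Moreover $u^\flat\to0$ in $\cE$, and the error term is $O(L^{-1/2})$. Hence
\begin{equation}\label{eq:vy}
0=\EE\int_0^1\Big(B-\frac13\int u^3\Big)dt .
\end{equation}
Subtract six times \eqref{eq:vy} from \eqref{eq:vx}. By \eqref{eq:coercive} we find $c<0$.

\subsection{Cherenkov radiation}
Fix a smooth $m\ge0$ with compact support in $\{1<\xi<2,\ |c|/2<|\sigma|^2<2|c|\}$ which is positive somewhere on $|\sigma|^2=|c|$. For $0\le K\le1$ let
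\[
k^K(t,x,y)=\int m(\xi,\sigma)\cos\big(\xi(x+\sigma\cdot y+(|\sigma|^2+K^2\xi^2)t)\big)\,d\xi\,d\sigma .
\]
Then $k^K(Kt,Kz)$ solves the linear equation. Since $c<0$,
\[
k_0:=\int_\R k^0(t,ct,0)\,dt=2\pi\int m(\xi,\sigma)\,\delta\big(\xi(c+|\sigma|^2)\big)\,d\xi\,d\sigma>0 .
\]
Stationary and nonstationary phase in $\sigma$ give $c_1\in(0,1)$ such that, uniformly in $K$ and $x$,
\begin{equation}\label{eq:k}
|k^K(t,x,y)|\lesssim\langle t\rangle^{-2}+\langle t\rangle^{-1}1_{\{c_1|t|\le|y|\le|t|/c_1\}} .
\end{equation}

Let $0<\varrho\le c_1/10$. Call $n\in\Z$ \emph{good} if
\[
|z_j-z_n-(c(j-n),0)|\le\varrho\,(K^{-1}+|j-n|)\qquad\text{for all }j\in\Z .
\]
For fixed $\varrho$, the probability that $0$ is good tends to $1$ as $K\to0$. For a large integer $T$, let $\mathcal G$ be the set of good $n\in[0,T)$, and put
\[
\Phi(t,z)=K\sum_{n\in\mathcal G}k^K\big(K(t-n),K(z-z_n)\big).
\]

\emph{Upper bound.} The function $\partial_x^{-1}\Phi$ is a free solution. It is a sum of space-time translates of one free solution whose Fourier transform lies in $C_c^\infty(\{\xi\ne0\})$. By \eqref{eq:disp}, the $L^2$ inner product of the terms $n$ and $n'$ is $O_K(\langle n-n'\rangle^{-3/2})$. Testing the equation with $\partial_x^{-1}\Phi$, we get
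\begin{equation}\label{eq:upper}
\int_0^T\!\!\int u^2\Phi=\Big[\int u\,\partial_x^{-1}\Phi\Big]_0^T=O_K(T^{1/2}).
\end{equation}

\emph{Lower bound.} We first claim that $|\Phi|\lesssim1$, uniformly in $\varrho,K,T$. Given $(t,z)$, let $n_0\in\mathcal G$ be nearest to $t$. Then $|y_n-y_{n_0}|\le\varrho(K^{-1}+2|t-n|)$ for all $n\in\mathcal G$. So the second term of \eqref{eq:k} is present only if $K|t-n|\le1$ or $|t-n|\sim|y-y_{n_0}|$. The claim follows.

Now let $j$ be good, $t\in[j,j+1]$ and $|z-z_j|\le L$, where $L\ge1$ and $KL\ll1$. For every $n\in\Z$,
\[
K(z-z_n)=(cK(t-n),0)+O\big(KL+\varrho\langle K(t-n)\rangle\big).
\]
By \eqref{eq:k}, the $n$-th value of $k^K$ is $O(\langle K(j-n)\rangle^{-2})$. The sum over all $n\in\Z$, multiplied by $K$, is thus a Riemann sum which tends to $k_0$ as $\varrho\to0$ and $KL\to0$. For small $\varrho$ and $KL$ it follows that
\[
\Phi(t,z)\ge\frac{k_0}2-CK\sum_{n\in\Z\setminus\mathcal G}\langle K(j-n)\rangle^{-2}.
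\]
For bad $j$, and for $|z-z_j|>L$, we use $|\Phi|\lesssim1$ instead. Summing over $0\le j<T$ and using stationarity, we obtain
\[
\EE\int_0^T\!\!\int u^2\Phi\ge T\Big(\frac{k_0M}2-C\,\mathbb P(0\text{ is not good})-C\,\EE\int_0^1\!\!\int_{|z|>L}u^2\Big)-\frac CK\log T .
\]
Choose $L$ large, then $\varrho$ small, then $K$ small, so that the bracket is positive. For large $T$ this contradicts \eqref{eq:upper}. Theorem \ref{thm:decay} is proved. \qed

\section{Proof of Theorem \ref{thm:main}(ii)}\label{sec:proof}
By the symmetry $(t,x)\mapsto(-t,-x)$ it suffices to consider $t\to+\infty$. Let $\beta=\min\{1/30,\delta_0/3\}$.

\begin{lemma}\label{lem:quiet}
There are $t_n\to\infty$ such that, with $g_n(t)=S(t-t_n)u(t_n)$ and $J_n=[t_n,\infty)$,
\[
\|g_n\|_{Z(J_n)}\to0,\qquad \|P_K\Pi_Hg_n\|_{L^4(J_n\times\R^3)}\to0\quad\text{for all }K,H .
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:decay} we can choose $t_n\ge n$ with $\int_{t_n-n}^{t_n}\|u\|_{L^3}dt\to0$. Write
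\[
g_n=S(t)\phi+f_n,\qquad f_n(t)=-\int_0^{t_n}S(t-\tau)\partial_x(u^2)\,d\tau .
\]
Fix $K,H$. We claim that $P_K\Pi_Hg_n\to0$ in $L^\infty(J_n\times\R^3)$. For $S(t)\phi$ this follows from \eqref{eq:disp} and density. The part $\tau\le t_n-n$ of $f_n$ is $O(n^{-1/2})$, by \eqref{eq:disp} and $u^2\in L^\infty L^1$. The remaining part is $O(\int_{t_n-n}^{t_n}\|u\|_{L^3}^2)$, by Bernstein's inequality. This proves the claim. Interpolating with Lemma \ref{lem:str}(a) and (c), we see that each block tends to $0$ in $L^4$ and in $X^q(J_n)$.

It remains to dominate the series defining the $Z$-norm. For $K\ge1$, Lemma \ref{lem:str}(c) suffices. Let $K<1$. The same lemma gives
\[
\|P_K\Pi_HS(t)\phi\|_{X^q}\lesssim K^{\frac12+2\beta+\delta_0}H\le K^{\frac12+5\beta}H .
\]
Integrating \eqref{eq:disp} in time, we get $\|P_K\Pi_Hf_n\|_{L^\infty(J_n\times\R^3)}\lesssim K^3\log(2+H/K)$. Moreover, $f_n$ is a free solution which is bounded in $L^2$. For $2<q_1<q$ we use
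\[
\|f\|_{X^q}\le\|f\|_{L^\infty}^{1-q_1/q}\|f\|_{X^{q_1}}^{q_1/q}
\]
together with Lemma \ref{lem:str}(c). As $q_1\to2$, the resulting power of $K$ tends to $3-5/q=\frac12+5\beta$. Hence $\|P_K\Pi_Hf_n\|_{X^q(J_n)}\lesssim K^{\frac12+\frac92\beta}H$, which is sufficient.
\end{proof}

Let $w=u-g_n$ and $\rho(T)=\|w\|_{W([t_n,T])}$. By \eqref{eq:trivial}, $\rho$ is finite and continuous, and $\rho(t_n)=0$. We show that, for a small $\rho_0>0$ and all large $n$, it never reaches $\rho_0$.

Suppose that $\rho(T)=\rho_0$, and let $J=[t_n,T]$. For large $n$ we have $\|u\|_{Z(J)}+\|w\|_{Z(J)}\lesssim\rho_0$, so $u$, $g_n$ and $w$ are tame on $J$. If $\rho_0\le H_*^{-5/2}$ is small, Proposition \ref{prop:short}(b) applies. Therefore
\[
\|\Pi_Hw\|_{Y(J)}\lesssim a_H:=\min\{\rho_0H^{3/2},\ H^{-1}+\rho_0H^{1/4}\}.
\]
Splitting the sum at $H=\rho_0^{-2/5}$, we find
\[
\sum_HH^{-\frac12+2\varepsilon_0}a_H^*\lesssim\rho_0^{\frac35-\frac65\varepsilon_0}.
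\]
Now $w=\cI(w,w)+\cI(g_n,g_n+2w)$. Corollary \ref{cor:weak} gives $\|\cI(w,w)\|_{W(J)}\lesssim\rho_0^{11/10}$. It also provides a summable majorant, independent of $n$ and $T$, for the blocks of the second term. Each of these blocks tends to $0$ as $n\to\infty$, uniformly in $T$, by Proposition \ref{prop:tri}(iii) and Lemma \ref{lem:quiet}. Thus
\[
\rho_0\le C\rho_0^{11/10}+o(1)\qquad(n\to\infty).
\]
This is false if $\rho_0$ is small and $n$ is large.

Consequently $\Pi_Hu\in Y([t_n,\infty))$ for every $H$. So $S(-t)\Pi_Hu(t)$ has finite $2$-variation in $L^2$, and it converges as $t\to\infty$. Since $S(-t)u(t)$ is bounded in $\cE$, it converges weakly in $\cE$, and strongly in $\cE^s$ for $s<1$, to some $\phi_+\in\cE$. \qed

\appendix
\section{The trilinear restriction estimate}\label{app:restr}
We prove Proposition \ref{prop:restr}. The proof uses the induction on scales of Guth \cite{Gu} and Bejenaru \cite{Be1} for the multilinear estimates of \cite{BCT}, the broad--narrow dichotomy of Bourgain and Guth \cite{BG}, and a form of Tao's $\varepsilon$-removal \cite{Tao99}. The value of $\varepsilon$ may change from line to line. The exponents $C$ do not depend on it, and implicit constants may depend on $\kappa$ unless they multiply $\kappa$.

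\subsection{A perturbed Loomis--Whitney inequality}
Fix an even function $w\sim\langle\cdot\rangle^{-20}$ on $\R^4$ with spectrum in the unit ball. For a cube $\QQ$, let $w_\QQ$ be its rescaled translate adapted to $\QQ$. We consider three configurations of index sets $A_i\subset\{1,2,3,4\}$ and exponents $p$:
\begin{enumerate}
\item[(1)] $A_i=\{i\}$ for $i=1,2,3$, and $p=1/2$;
\item[(2)] the same, with one set $A_j$ replaced by $\{j,4\}$;
\item[(3)] $A_i=\{i\}$ for $i=1,\dots,4$, and $p=1/3$.
\end{enumerate}

\begin{lemma}\label{lem:LW}
Let $\varepsilon>0$ and let $\kappa$ be small enough. Let $e_1,\dots,e_4\in\R^4$ be bounded vectors with $|\det(e_1,\dots,e_4)|\gtrsim\delta$, where $\delta\le1$. Let $g_i\ge0$ be bounded, and assume that
\[
|e_k\cdot\Xi|\lesssim\delta(\kappa|\Xi|+R^{-1})\qquad\text{for }k\in A_i,\ \Xi\in\operatorname{supp}\hat g_i .
\]
For a cube $\bb$ of side $r$ put $m_i(\bb)=r^{-|A_i|}\int g_iw_\bb$. If a cube $\QQ$ of side $R$ is tiled by cubes $\bb$ of side $r$, then
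\[
\sum_\bb\prod_im_i(\bb)^p\lesssim\delta^{-C}(R/r)^\varepsilon\prod_im_i(\QQ)^p .
\]
\end{lemma}
\begin{proof}
At the cost of $\delta^{-C}$, a linear change of variables reduces matters to the standard basis and $\delta=1$. It suffices to treat one step, from side $r$ to side $r/\kappa\le R$, with a constant $C_0$ independent of $\kappa$. Iteration then gives the factor $(R/r)^{\log C_0/\log(1/\kappa)}$.

So let $\QQ$ have side $r/\kappa$. Put $G_i=g_i*r^{-4}w(\cdot/r)$. Then $m_i(\bb)$ is $r^{4-|A_i|}$ times the value of $G_i$ at the center of $\bb$. On the spectrum of $G_i$ we have $|\Xi|\le1/r$, and $|\Xi_k|\lesssim\kappa/r$ for $k\in A_i$. Hence $G_i$ is reproduced by an $L^1$-normalized Schwartz kernel of length $r/\kappa$ in the directions $A_i$ and of length $r$ in the others.

Let $\bar m_i(\bb)$ be the maximum of $m_i$ over the cubes in $\QQ$ obtained by moving $\bb$ in the directions $A_i$. This is a function of the remaining $4-|A_i|$ coordinates. By the reproducing formula, its sum over these coordinates is
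\[
\lesssim(r/\kappa)^{-|A_i|}\int G_iw_\QQ\lesssim m_i(\QQ).
\]
Each coordinate occurs in at least $1/p$ of the functions $\bar m_i$. So H\"older's inequality, applied in one coordinate after the other (cf.\ \cite{Fi}), gives $\sum_\bb\prod\bar m_i^p\le\prod(\sum\bar m_i)^p$.
\end{proof}

\subsection{Geometry}
We work in the coordinates \eqref{eq:coord}. Let $h=(s/N)^2$, so that $\Gamma^{-2}\lesssim h\le1$. Put $\mu_1=K/N$ and $\mu_2=\mu_3=1$. In terms of the dual variables $(\xi',\eta_1',\eta_2')$, let
\[
\alpha=(h\xi',h\eta_1',\eta_2')=\Big(\frac\xi K,\frac{\eta_1}{KN},\frac{\eta_2}{Ks}\Big).
\]
The sets $\Sigma_j$ are convex in $\zeta$ and have diameter $O(\kappa)$ in $\alpha$. A wave with frequency in $\Sigma_j$ travels in the space-time direction
\[
n=\mu_j\Big(1,\ \frac{|\sigma|^2-3\xi^2+3\xi_2^2}{NK},\ -\frac{2\sigma^{(1)}}K,\ -\frac{2N\sigma^{(2)}}{Ks}\Big).
\]
On each $\Sigma_j$ this is a bounded Lipschitz function of $\alpha$. Its last component is $n^{(4)}=-2\eta_2'\,\mu_jN/\xi=O(\kappa)$.

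Let $n_j=n(\zeta_j)$ and $e_4=(0,0,0,1)$. Regard the $\sigma_j$ and $\nu$ as scalars. By \eqref{eq:res}, summing over cyclic permutations,
\[
\sum(\sigma_1^2-3\xi_1^2)(\sigma_2-\sigma_3)=-(\nu^3+9\nu)\,\xi_1\xi_2\xi_3 .
\]
It follows that $|\det(n_1,n_2,n_3,e_4)|\sim1$.

A \emph{wave of type $j$} is a sequence $u_j=(S(t)f_l)_l$ with all $\hat f_l$ supported in $\Sigma_j$. We set
\[
|u_j|^2=\sum_l|S(t)f_l|^2,\qquad \|u_j\|^2=\mu_j\sum_l\|f_l\|^2_{L^2(dz')},\qquad m_j(\bb)=r^{-1}\int|u_j|^2w_\bb,
\]
where $r$ is the side of $\bb$. Then $m_j(\bb)\lesssim\|u_j\|^2$. For $j=2,3$ this is conservation of the $L^2$-norm. For $j=1$ it follows from Plancherel's theorem on the hyperplanes $y_1'=\text{const}$, since the $y_1'$-velocity has size $1/\mu_1$.

The spectrum of $|u_j|^2$ consists of differences $\Xi$ of two space-time frequencies. Such a difference is orthogonal to the mean of $n$ over the segment joining them. Hence $|n_j\cdot\Xi|\lesssim\kappa|\Xi|$. More generally, if the frequencies lie in a convex set of $\alpha$-diameter $\kappa\delta$, then $|n\cdot\Xi|\lesssim\kappa\delta|\Xi|$ for every value of $n$ on that set.

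Write $I(\bb)=\int_\bb|u_1||u_2||u_3|$.

\subsection{Proof of Proposition \ref{prop:restr}}
\emph{Step 1: local estimates.} Let $\bb$ have side $r\ge1$. Suppose that for one index $j$ we have $|\Xi_4|\lesssim\kappa|\Xi|+1/r$ on the spectrum of $|u_j|^2$. Then
\begin{equation}\label{eq:A1}
I(\bb)\lesssim(r\Gamma)^\varepsilon r^{-1/2}\prod m_i(\bb)^{1/2}.
\end{equation}
Indeed, the space-time spectrum of $u_2$ has diameter $O(1/h)$. On a cube $\bb'$ of side $\sim h$, Bernstein's inequality therefore gives $I(\bb')\lesssim h^{-2}\prod(\int|u_i|^2w_{\bb'})^{1/2}$. This is exactly the summand in configuration (2) of Lemma \ref{lem:LW}, and the lemma yields \eqref{eq:A1}.

The hypothesis always holds for $r=1$. Combining this case with configuration (1), we get for all cubes of side $r\ge1$
\begin{equation}\label{eq:A2}
I(\bb)\lesssim(r\Gamma)^\varepsilon\prod m_i(\bb)^{1/2}.
\end{equation}

\emph{Step 2: counting cells in a cube.} There is $p_0\in[8/9,1)$ such that, for waves of unit norm and every cube $\QQ$ of side $T\ge1$,
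\begin{equation}\label{eq:A3}
\#\{\cc\subset\QQ:I(\cc)>\lambda\}\lesssim(T\Gamma)^\varepsilon\lambda^{-p_0}.
\end{equation}
For $\lambda\ge1/2$ this follows from \eqref{eq:A2}. Let $\lambda<1/2$, and let $\delta^{-1}$ be an integer to be chosen. Split each $\Sigma_i$ into $O(\delta^{-3})$ caps $\theta$ of side $\kappa\delta$ in $\alpha$, and let $n(\theta)$ be a value of $n$ on $\theta$. Cover $\QQ$ by cubes $\bb$ of side $1/\delta$.

For fixed $\bb$, let $x_i^\theta$ be the value of $m_i(\bb)$ for the part of $u_i$ in $\theta$, and let $x_i=\sum_\theta x_i^\theta$. Since $w_\bb$ has spectrum in a ball of radius $\delta$, the caps are almost orthogonal with respect to this weight. Choose $j$ with $x_j$ maximal, and for each $i$ choose $\theta_i$ with $x_i^{\theta_i}$ maximal. Let $\pi$ be the hyperplane spanned by the three vectors $n(\theta_i)$. Call $\bb$ \emph{broad} if some cap $\theta$ of type $j$ satisfies
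\[
x_j^\theta\ge\delta^4x_j\qquad\text{and}\qquad\operatorname{dist}(n(\theta),\pi)\ge\delta,
\]
and \emph{narrow} otherwise.

Let $\bb$ be narrow. Split $u_j=u'+u''$, where $u'$ collects the caps with $\operatorname{dist}(n(\theta),\pi)<\delta$. Then $u''$ has local mass $O(\delta x_j)$, and we apply \eqref{eq:A2} to it. The hyperplane $\pi$ is the graph of a linear form of norm $O(\kappa)$ in the first three coordinates. So for two frequencies of $u'$, with difference $\Xi$, the values of $n^{(4)}$ differ by $O(\delta+\kappa|\Xi|)$. By the formula for $n^{(4)}$, the same holds for the values of $\eta_2'$. Thus \eqref{eq:A1} applies to $u'$, and altogether
\[
I(\bb)\lesssim(\Gamma/\delta)^\varepsilon\delta^{1/2}(x_1x_2x_3)^{1/2}.
\]
Apply configuration (1) to $g_i=\sum_\theta|u_i^\theta|^2$. It shows that the narrow cubes contain $O((T\Gamma/\delta)^\varepsilon\delta^{1/2}\lambda^{-1})$ cells with $I>\lambda$.

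If $\bb$ is broad, then $|\det(n(\theta_1),n(\theta_2),n(\theta_3),n(\theta))|\gtrsim\delta$. By the choice of $j$,
\[
x_1^{\theta_1}x_2^{\theta_2}x_3^{\theta_3}x_j^\theta\gtrsim\delta^{13}(x_1x_2x_3)^{4/3}.
\]
Apply configuration (3) to each of the $O(\delta^{-12})$ quadruples of caps. This gives
\[
\sum_{\bb\text{ broad}}(x_1x_2x_3)^{4/9}\lesssim\delta^{-C}T^\varepsilon .
\]
If $\bb$ contains a cell with $I>\lambda$, then $(x_1x_2x_3)^{1/2}\gtrsim(\Gamma/\delta)^{-\varepsilon}\lambda$ by \eqref{eq:A2}. So the broad cubes contain $O(\delta^{-C}(T\Gamma)^\varepsilon\lambda^{-8/9})$ such cells. Taking for $\delta$ a small fixed power of $\lambda$ proves \eqref{eq:A3}.

\emph{Step 3: removal of $T^\varepsilon$.} Let $\lambda\le1$, and take any $\mathsf n$ cells with $I>\lambda$. For $T_1\ge1$, group them into clusters $\mathcal X_k$ of diameter $O(\mathsf nT_1)$ with mutual distances at least $T_1$.

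Fix a type $j$ and a smooth cutoff $\chi$ which equals $1$ on $\Sigma_j$ and is adapted to the set obtained by doubling $\kappa$. Let $\mathcal A_k:L^2(dz')\to L^2(\mathcal X_k)$ be the map $f\mapsto S(t)\chi(D)f$. The kernel of $S(t)\chi(D)^2$ is $O(\Gamma^C|(t',z')|^{-1/2})$. For $|z'|\le\Gamma^C|t'|$ this follows from van der Corput's lemma in $\eta_2'$, since the second derivative of the phase is $\gtrsim|t'|$. Elsewhere it follows by integration by parts. Hence
\[
\|\mathcal A_k\mathcal A_l^*\|\lesssim\mathsf n\,\Gamma^CT_1^{-1/2}\qquad\text{for }k\ne l .
\]
Let $\mathcal E_k$ be the spectral projection of $\mathcal A_k^*\mathcal A_k$ to $[\varkappa^2,\infty)$. Then
\[
\|\mathcal A_k(1-\mathcal E_k)\|\le\varkappa,\qquad \|\mathcal E_k\mathcal E_l\|\le\varkappa^{-2}\|\mathcal A_k\mathcal A_l^*\| .
\]
Choose $\varkappa=\lambda(2\Gamma)^{-C}$ and then $T_1=(2\mathsf n\Gamma/\lambda)^{C'}$, with $C$ and $C'$ large. By Schur's test, $\sum_k\|\mathcal E_kf\|^2\lesssim\|f\|^2$.

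On $\mathcal X_k$, replace each component $f_l$ of each wave by $\chi(D)\mathcal E_kf_l$. All waves are $O(\Gamma^C)$ pointwise, so we still have $I>\lambda/2$ on every cell of $\mathcal X_k$. The new waves have norms $a_{j,k}$ with $\sum_ka_{j,k}^2\lesssim1$. We apply \eqref{eq:A3}, with $2\kappa$ in place of $\kappa$, to each cluster. Since $p_0\ge2/3$, H\"older's inequality gives
\[
\mathsf n\lesssim(\mathsf nT_1\Gamma)^\varepsilon\sum_k\Big(\frac{a_{1,k}a_{2,k}a_{3,k}}\lambda\Big)^{p_0}\lesssim\Big(\frac{\mathsf n\Gamma}\lambda\Big)^{C\varepsilon}\lambda^{-p_0}.
\]
Also $I(\cc)\lesssim\Gamma^\varepsilon$ by \eqref{eq:A2}. Thus, for a fixed $p_1\in(p_0,1)$ and every $\varepsilon>0$, waves of unit norm satisfy
\begin{equation}\label{eq:A4}
\sum_\cc I(\cc)^{p_1}\lesssim\Gamma^\varepsilon .
\end{equation}

\emph{Step 4: transfer to $Y$.} Normalize $u_j\in Y$ so that $\mu_j^{1/2}\|u_j\|_Y=1$, the norm being computed with $dz'$. Decompose $u_j=\sum_ku_j^k$ by (Y3). Each $|u_j^k|$ is dominated pointwise by a wave of norm $O(1)$, and also by $\Gamma^C2^{-k}$. Fix $p_*\in(p_1,1)$. By \eqref{eq:A4},
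\[
\sum_\cc\|u_1^{k_1}u_2^{k_2}u_3^{k_3}\|_{L^1(\cc)}^{p_*}\lesssim\Gamma^\varepsilon\min\{1,\Gamma^C2^{-\max k_j}\}^{p_*-p_1}.
\]
Summing over $k_1,k_2,k_3$ costs a factor $(\log\Gamma)^3$.

Finally, $dt\,dz=T_0\mathcal J\,dt'dz'$ with $\mathcal J=NKT_0^2/s$. Returning to the original variables produces the factor $T_0\mathcal J\cdot\mu_1^{1/2}\mathcal J^{-3/2}=s^{1/2}/N$. \qed

\section{The ground state and global weak solutions}\label{app:exist}
The quotient $M^{1/2}A^{3/2}B/(\int f^3)^2$ is invariant under the dilations $f(\lambda x,\mu y)$. By the weighted inequality of arithmetic and geometric means, $(M+A+B)^3$ is at least a fixed multiple of $M^{1/2}A^{3/2}B$, with equality exactly when $M:A:B=1:3:2$. These ratios can always be arranged by a dilation. Hence $Q$ has these ratios and minimizes the invariant quotient. Its equation gives $\int Q^3=M+A+B=6M(Q)$. This proves \eqref{eq:GN}, and it shows that $E(Q)=A(Q)/6$.

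Write $\rr=\rr(f)$. From \eqref{eq:GN} we obtain
\[
E(f)\ge\frac{A}2\Big(1-\frac23\rr\Big),\qquad E(f)\ge\Big(1-\sqrt{2\rr/3}\Big)\frac{A+B}2 .
\]
The first inequality can be rewritten as
\[
\frac{M(f)E(f)}{M(Q)E(Q)}\ge3\rr^2-2\rr^3 .
\]
The right-hand side increases on $[0,1]$ and equals $243/250$ at $\rr=9/10$. Consider a curve which is continuous in $\cE$, starts from data satisfying \eqref{eq:threshold}, and along which $M$ and $E$ do not exceed their initial values. By continuity it satisfies \eqref{eq:trap}, and by the second inequality it is bounded in $\cE$.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $\mathcal P_n$ be the sharp projection to $\{1/n\le|\xi|\le n,\ |\eta|\le n\}$. The problem
\[
\partial_tu_n=i\omega(D)u_n-\mathcal P_n\partial_x(u_n^2),\qquad u_n(0)=\mathcal P_n\phi,
\]
is an ordinary differential equation in $\mathcal P_nL^2$ which conserves $M$ and $E$. Its solutions are therefore global. Since $\mathcal P_n\phi\to\phi$ in $\cE$, for large $n$ they are bounded in $\cE$ and satisfy \eqref{eq:trap}, uniformly in $n$. They also obey \eqref{eq:trivial}. So a subsequence converges in $C_{\rm loc}(\R;L^2_{\rm loc})$ to a weak solution with datum $\phi$. The limit inherits both bounds by weak lower semicontinuity.
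\end{proof}

\end{document}
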